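\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Gtwo}{\mathrm{G}_2}
\newcommand{\e}{\varepsilon}
\newcommand{\G}{\Gamma}
\newcommand{\om}{\omega}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}

\title[Simply connected symplectic half-flat manifolds]{Compact simply connected symplectic half-flat manifolds with $b_3=0$}
\author{Claude}
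\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct infinitely many compact simply connected $6$-manifolds with a symplectic half-flat structure and $b_3=0$. None of them admits a Calabi--Yau structure. We also realize every finitely presented group as the fundamental group of a compact symplectic half-flat manifold. For this we prove that every compact Type IIA orbifold has a Type IIA resolution, and that every compact Type IIA manifold is symplectic half-flat for the same symplectic form.
\end{abstract}

\maketitle

\section{Introduction}

An $\SU(3)$ structure on a $6$-manifold $N$ is given by a $2$-form $\om$ and a $3$-form $\psi$ which, in suitable linear coordinates $z_j=x_j+iy_j$ on each tangent space, read
$$
\om=\sum_{j=1}^3 dx_j\wedge dy_j,\qquad \psi=\re(dz_1\wedge dz_2\wedge dz_3).
$$
The structure is \emph{symplectic half-flat} if $d\om=0$ and $d\psi=0$. In that case $(N,\om)$ is a symplectic manifold with $c_1=0$, the form $\psi$ is a calibration, and $dt\wedge\om+\psi$ is a closed $\Gtwo$ structure on the Riemannian product $S^1\times N$. If the imaginary part of the complex volume form is closed too, then $N$ is a Calabi--Yau manifold. When the norm of $\psi$ is allowed to vary from point to point one obtains the weaker notion of a \emph{Type IIA structure}. It arises from the supersymmetry equations studied by Tseng and Yau \cite{TY2}, and it is the setting of the flow of Fei, Phong, Picard and Zhang \cite{FPPZ}.

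This paper concerns the question of how far the topology of a compact symplectic half-flat manifold can be from that of a Calabi--Yau manifold. Conti and Tomassini \cite{CT} classified the nilmanifolds with an invariant structure of this type. Solvmanifolds were studied by de Bartolomeis and Tomassini \cite{dBT} and by Fern\'andez, Manero, Otal and Ugarte \cite{FMOU}. Further examples are the twistor spaces of hyperbolic $4$-manifolds with the symplectic form of Reznikov \cite{Rez}; see Xu \cite{Xu} and the classification of homogeneous examples by Podest\`a and Raffero \cite{PR}. The compact manifolds so obtained have infinite fundamental group. To our knowledge it has been open whether a compact simply connected symplectic half-flat manifold must admit a Calabi--Yau structure, and whether the Betti numbers of such manifolds are bounded.

If one forgets the $3$-form, much more is known. Fine and Panov resolved twistor spaces of hyperbolic orbifolds to obtain symplectic $6$-manifolds with $c_1=0$ that are simply connected with $b_3=0$ \cite{FP1}, or have any prescribed finitely presented fundamental group \cite{FP2}. We show that this variety persists in the presence of $\psi$. The first step is a resolution method, with no restriction on the isotropy groups:

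\begin{theorem}\label{thm:resol}
Let $(X,\om,\psi)$ be a compact Type IIA orbifold and let $O$ be a neighbourhood of its singular locus $S$. There are a compact Type IIA manifold $(\wt X,\wt\om,\wt\psi)$ and a continuous map $\pi\colon\wt X\to X$ such that:
\begin{enumerate}
\item $\pi$ restricts to a diffeomorphism $\wt X-\pi^{-1}(S)\to X-S$.
\item $\wt\om=\pi^*\om$ and $\wt\psi=\pi^*\psi$ outside $\pi^{-1}(O)$.
\end{enumerate}
\end{theorem}

The scheme of the proof is that of Mart\'in-Merch\'an \cite{MM}, who, building on Joyce and Karigiannis \cite{JK}, resolved closed $\Gtwo$ orbifolds $M/\ZZ_2$ whose singular locus has a closed $1$-form without zeros. She replaces the structure near the singular locus by a model which is homogeneous on the fibres of the normal bundle, by cutting off a radial primitive of the difference, and then resolves the model. Her theorem applies to $S^1\times X$, with the $1$-form $dt$, when $X$ is a quotient by $\ZZ_2$. It relies on the fact that $\Gtwo$ forms are an open set, whereas here the equation $\om\wedge\psi=0$ has to survive the cut-off. We achieve this by integrating radially twice, which produces a second order potential for the $3$-form.

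The norm of $\wt\psi$ is not under control near the exceptional set. Our second result removes this defect, and plays the part that Yau's theorem plays for K\"ahler manifolds:

\begin{theorem}\label{thm:norm}
Let $(N,\om,\psi)$ be a compact Type IIA manifold and let $v$ be a smooth function with $0<v<|\psi|$. There is a Type IIA structure $(\om,\psi')$ with $[\psi']=[\psi]$ such that $\psi'$ has norm $v$ in its own metric. In particular, $(N,\om)$ admits a symplectic half-flat structure.
\end{theorem}

We first solve the equation approximately by means of rapidly rotating perturbations, in the manner of Nash \cite{Nash}; convex integration was applied to open conditions on closed stable forms by Mayther \cite{May}. An elliptic equation and a degree argument then give an exact smooth solution.

Applying both theorems to the orbifolds considered by Fine and Panov we obtain our main result:

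\begin{theorem}\label{thm:main}
\leavevmode
\begin{enumerate}
\item There are compact simply connected symplectic half-flat manifolds with $b_3=0$ and arbitrarily large $b_2$. They admit no K\"ahler structure with $c_1=0$.
\item Every finitely presented group is the fundamental group of a compact symplectic half-flat manifold.
\end{enumerate}
\end{theorem}

The choice of orbifolds and the resulting topology are due to \cite{FP1,FP2} and to Panov and Petrunin \cite{PP}. What is new in Theorem \ref{thm:main} is the closed $3$-form of constant norm on the resolutions.

Section \ref{sec:pre} contains the definitions and the linear algebra that we need. Theorems \ref{thm:resol} and \ref{thm:norm} are proved in sections \ref{sec:resol} and \ref{sec:norm}. Section \ref{sec:topo} deals with the topology of the resolution, and the examples are constructed in section \ref{sec:ex}.

\section{Preliminaries}\label{sec:pre}

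\subsection{Orbifolds}
Our orbifolds are connected and effective. They are covered by charts $V/\G$, with $\G$ a finite group acting linearly on an open set $V\subset\RR^6$. A tensor is a compatible family of invariant tensors on the sets $V$. The singular locus $S$ consists of the points $x$ whose isotropy group $\G_x$ is non-trivial. Fundamental groups and cohomology groups always refer to the underlying topological space, and Betti numbers are taken over $\QQ$.

\subsection{Type IIA structures}
References for this subsection are \cite{FPPZ} and \cite{Hit}. Let $(T,\om)$ be a symplectic vector space of dimension $6$. A $3$-form $\eta$ is \emph{primitive} if $\om\wedge\eta=0$. We call a $3$-form $\psi$ \emph{positive} if there are linear coordinates and a number $u$ such that
\begin{equation}\label{eq:std}
\om=\sum_{j=1}^3dx_j\wedge dy_j,\qquad \psi=e^{u/2}\re(dz_1\wedge dz_2\wedge dz_3).
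\end{equation}
The stabilizer of $(\om,\psi)$ is $\SU(3)$. Hence $\psi$ determines the number $u=u(\psi)$, a complex structure $J$, a metric $g$ and the form $\wh\psi=e^{u/2}\im(dz_1\wedge dz_2\wedge dz_3)$. Note that $|\psi|^2=4e^u$.

The positive forms are an orbit of $\mathrm{Sp}(6,\RR)\times\RR_{>0}$ of dimension $14$, so they are open among the primitive forms. By homogeneity there are universal constants $0<\e_0<1$ and $c_0>0$ with the following property. If $\psi$ is positive and $\psi'$ is primitive with $|\psi'-\psi|<\e_0|\psi|$, then $\psi'$ is positive, the norms that $\psi$ and $\psi'$ induce on $3$-forms differ by a factor at most $2$, and
\begin{equation}\label{eq:lip}
|\psi|\,|du_{\psi'}-du_\psi|\leq c_0\,\frac{|\psi'-\psi|}{|\psi|}.
\end{equation}
Here $du_\psi$ is the differential of the function $u$ at $\psi$, and norms are those of $\psi$.

\begin{definition}
A \emph{Type IIA structure} on a $6$-dimensional manifold or orbifold consists of a symplectic form $\om$ and a closed $3$-form $\psi$ which is positive at every point. It is \emph{symplectic half-flat} if $u(\psi)=0$.
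\end{definition}

For instance, a K\"ahler form and the real part of a holomorphic volume form make up a Type IIA structure.

\subsection{Potentials}
On a symplectic $6$-manifold the map $L=\om\wedge\cdot\,\colon\Lambda^2\to\Lambda^4$ is an isomorphism. We shall use the second order operator
$$
D=dL^{-1}d\colon\Omega^3\to\Omega^3,
$$
which appears in the symplectic Hodge theory of \cite{TY1} and in the flow of \cite{FPPZ}. The form $D\alpha$ is exact, and it is primitive because $\om\wedge D\alpha=d(d\alpha)=0$. The symbol of $D$ at a covector $\xi$ is $\sigma_\xi(\tau)=\xi\wedge L^{-1}(\xi\wedge\tau)$.

Given a positive form $\psi$ and $\xi\neq0$, choose coordinates as in (\ref{eq:std}) with $\xi=|\xi|dx_1$. Let $\Lambda^-_\xi$ be the $3$-dimensional space of anti-self-dual $2$-forms in the variables $z_2,z_3$. For $b\in\Lambda^-_\xi$ put
$$
\tau(b)=e^{u/2}|\xi|^{-2}dy_1\wedge b.
$$
Both $\Lambda_\xi^-$ and $\tau$ depend only on $(\psi,\xi)$, and they do so smoothly.

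\begin{lemma}\label{lem:alg}
The following statements hold:
\begin{enumerate}
\item $du_\psi(\sigma_\xi\wh\psi)=|\xi|^2$ and $|\sigma_\xi\wh\psi|\leq|\xi|^2|\psi|$.
\item If $b\in\Lambda^-_\xi$ and $|b|^2=2a^2<2$, then $\eta=\sigma_\xi\tau(b)$ has norm $|a||\psi|/\sqrt2$. The form $\psi+\eta$ is positive and
$$
u(\psi+\eta)=u(\psi)+\tfrac12\log(1-a^2).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $u(\psi)=0$ and $\xi=dx_1$. Write $\om=dx_1\wedge dy_1+\om_1$ and $dz_2\wedge dz_3=\om_2+i\om_3$. Then
$$
\psi=dx_1\wedge\om_2-dy_1\wedge\om_3,\qquad \wh\psi=dx_1\wedge\om_3+dy_1\wedge\om_2.
$$
If $\beta$ is a $2$-form in $z_2,z_3$ with $\beta\wedge\om_1=0$, then $dx_1\wedge dy_1\wedge\beta=L\beta$. Therefore $\sigma_\xi\wh\psi=dx_1\wedge\om_2$ and $\eta=dx_1\wedge b$, which gives the claims on norms.

The functional $du_\psi$ is $\SU(3)$-invariant, so it is determined by the values $du_\psi(\psi)=2$ and $du_\psi(\wh\psi)=0$. Thus $du_\psi=\frac12\langle\psi,\cdot\rangle$, and (1) follows.

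For (2) let $c=\sqrt{1-a^2}$ and $\om_2'=(\om_2+b)/c$. The forms $\om_1,\om_2',\om_3$ have the same wedge products as $\om_1,\om_2,\om_3$, and replacing $b$ by $tb$ joins the two triples through triples with this property. Hence they differ by a linear change of coordinates of $\RR^4$. With $x=\sqrt c\,x_1$ and $y=y_1/\sqrt c$ we have
$$
\om=dx\wedge dy+\om_1,\qquad \psi+\eta=\sqrt c\,(dx\wedge\om_2'-dy\wedge\om_3).
$$
So $\psi+\eta$ is positive and $e^{u(\psi+\eta)}=c$.
\end{proof}

\section{Resolution process}\label{sec:resol}

Let $(X,\om,\psi)$ be a compact Type IIA orbifold. Each isotropy group acts on the tangent space as a subgroup of $\SU(3)$, so each of its non-trivial elements fixes either a complex line or only the origin. Let $S_0$ be the set of points whose isotropy group fixes no non-zero vector. It is finite. The set $S-S_0$ has finitely many components. Each of them is a smooth surface with $J$-invariant tangent planes, along which the isotropy is a subgroup of $\SU(2)$. We call these components, and the points of $S_0$, the \emph{strata} of $S$.

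The normal bundle $\nu$ of a stratum $C$ is defined in each chart, where it carries an action of the isotropy group. All the constructions below are invariant under this action and compatible with changes of chart. We use the exponential map of $g$ to identify a neighbourhood of $C$ with a fibrewise star-shaped neighbourhood of the zero section, and we denote by $r$ the norm on $\nu$.

In subsections \ref{sub:inter} and \ref{sub:model} we modify $\psi$ so that it becomes the real part of a holomorphic volume form near $S$. The resolution is carried out in subsection \ref{sub:resol}.

\subsection{Interpolation}\label{sub:inter}
Let $F_t$ be the multiplication by $t$ on $\nu$ and let $\mathcal R$ be the radial vector field. The operator
$$
\mathcal H\eta=\int_0^1F_t^*(i(\mathcal R)\eta)\,\frac{dt}{t}
$$
satisfies $d\mathcal H\eta=\eta$ whenever $\eta$ is closed and vanishes at the points of $C$. If $\eta=O(r^k)$ then $\mathcal H\eta=O(r^{k+1})$. If $\eta$ vanishes at all the points of a fibre, so does $\mathcal H\eta$.

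\begin{lemma}\label{lem:inter}
Let $(\om,\psi)$ and $(\om,\psi')$ be Type IIA structures near a stratum $C$. Suppose that $\psi'-\psi$ vanishes at the points of $C$, and on all the fibres over the complement of a compact set $C'\subset C$. For every small $\e>0$ there is a Type IIA structure $(\om,\psi_\e)$ such that $\psi_\e=\psi'$ near $C$ and $\psi_\e-\psi$ is supported in the part of $\{r\leq\e\}$ lying over $C'$.
\end{lemma}

\begin{proof}
The form $\eta=\psi'-\psi$ is closed, primitive and $O(r)$. Thus $\beta=\mathcal H\eta$ is $O(r^2)$ and $d(\om\wedge\beta)=\om\wedge\eta=0$. Integrating once more we obtain $\alpha=\mathcal H(\om\wedge\beta)$, which is $O(r^3)$, is supported over $C'$ and satisfies
$$
D\alpha=dL^{-1}(\om\wedge\beta)=\eta.
$$
Let $\varpi$ be a smooth function with $\varpi=1$ on $(-\infty,\frac12]$ and $\varpi=0$ on $[1,\infty)$, and define
$$
\psi_\e=\psi+D(\varpi(r/\e)\alpha).
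$$
This form is closed and primitive, and equals $\psi'$ for $r\leq\e/2$. Since $\alpha$ is smooth, $\nabla\alpha=O(r^2)$ and $\nabla^2\alpha=O(r)$. Hence $|\psi_\e-\psi|=O(\e)$, and $\psi_\e$ is positive for small $\e$.
\end{proof}

\subsection{The local model}\label{sub:model}

\begin{proposition}\label{prop:model}
One can modify $\psi$ inside $O$, keeping it closed and positive, so that $J$ is integrable and $\Omega=\psi+i\wh\psi$ is holomorphic on a neighbourhood $U\subset O$ of $S$.
\end{proposition}

\begin{proof}
Around each point of $S_0$ take an equivariant Darboux chart, and apply Lemma \ref{lem:inter} with $\psi'$ the constant form that agrees with $\psi$ at the origin. So we may assume that $(\om,\psi)$ has constant coefficients in a ball around each point of $S_0$. From now on $g$ and $J$ refer to this new structure.

Let $C$ be a component of $S-S_0$. It is a Riemann surface and $\nu$ is a Hermitian bundle of rank $2$. The part of $C$ outside the balls is compact. Inside them $C$ is a union of punctured complex lines, which we call the ends of $C$.

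The complex linear part of the normal Levi-Civita connection defines a Cauchy--Riemann operator $\bar\partial$ on $\nu$. The values of $\Omega$ along $C$ form a nowhere-vanishing section $\Omega_C$ of $K_C\otimes\det\nu^*$, so $\bar\partial\Omega_C=2\gamma\otimes\Omega_C$ for a $(0,1)$-form $\gamma$ on $C$. This form vanishes on the ends. We give $\nu$ the operator $\bar\partial+\gamma\,\mathrm{Id}$. It is integrable because $C$ has complex dimension $1$, and it makes $\Omega_C$ holomorphic.

In a holomorphic trivialization of $\nu$ write $\Omega_C=f(z)\,dz\otimes(dw_1\wedge dw_2)$, and consider on the total space the forms
$$
\Omega'=f(z)\,dz\wedge dw_1\wedge dw_2,\qquad \om'=\mathrm{pr}^*(\om|_C)+\tfrac i2\partial\bar\partial r^2,
$$
where $\mathrm{pr}\colon\nu\to C$ is the projection. The first is a holomorphic volume form, independent of the trivialization. The second is a K\"ahler form near the zero section. They agree with $\Omega$ and $\om$ at the points of $C$, and on a neighbourhood of the ends.

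Put $\om_t=\om'+t(\om-\om')$ and define $Y_t$ near $C$ by $i(Y_t)\om_t=-\mathcal H(\om-\om')$. These vector fields are $O(r^2)$ and vanish near the ends. Their time one flow $\Phi$ is therefore defined near $C$, is the identity near the ends, and fixes $C$ with derivative the identity. By Moser's argument $\Phi^*\om=\om'$. After shrinking the tubular neighbourhood, Lemma \ref{lem:inter} applies to $\psi'=(\Phi^{-1})^*\re\Omega'$. For small $\e$ the modifications for different components have disjoint supports contained in $O-S_0$.
\end{proof}

\subsection{Resolution of the local model}\label{sub:resol}
The open set $U$ is now a complex orbifold with K\"ahler form $\om$ and holomorphic volume form $\Omega$. It has holomorphic charts $V/\G$ with $V\subset\CC^3$ and $\G\subset\mathrm{SL}(3,\CC)$.

Recall that a \emph{$\G$-cluster} is an invariant finite subscheme $A\subset\CC^3$ such that $H^0(\mathcal O_A)$ is the regular representation. Bridgeland, King and Reid \cite[Theorem 1.2]{BKR} proved that the space of $\G$-clusters is smooth and is a projective crepant resolution of $\CC^3/\G$. Clusters are transported by equivariant biholomorphisms. Moreover, near a point with stabilizer $\G'\subset\G$, a $\G$-cluster is the union of $[\G:\G']$ disjoint translates of a $\G'$-cluster. So these resolutions glue to a proper holomorphic map
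$$
\pi\colon\wt U\to U
$$
which is an isomorphism over $U-S$. The form $\pi^*\Omega$ extends to a holomorphic volume form $\wt\Omega$ on $\wt U$.

The next lemma is a standard fact in K\"ahler geometry. We give the proof because $U$ is not compact and we need control of the support.

\begin{lemma}\label{lem:kahler}
There is a K\"ahler form $\wt\om$ on $\wt U$ which equals $\pi^*\om$ outside a compact set.
\end{lemma}

\begin{proof}
Call a tangent vector of $\wt U$ \emph{vertical} if it annihilates the pullback of every local holomorphic function on $U$. Over a chart, let $\lambda_\G$ be the line bundle with fibre $\det H^0(\mathcal O_A)$ at a cluster $A$. The space of clusters embeds in the product of $\CC^3/\G$ with a Grassmannian of quotients of the polynomials of bounded degree, and $\lambda_\G$ is the pullback of the Pl\"ucker bundle. Thus $\lambda_\G$ has a metric whose curvature is positive on non-zero vertical vectors.

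Under an inclusion of charts, $\lambda_\G$ is identified with $\lambda_{\G'}^{[\G:\G']}$, canonically up to sign. If $n$ is a common multiple of the orders of the isotropy groups, the bundles $\lambda_\G^{2n/|\G|}$ therefore glue to a line bundle on $\wt U$ which is trivialized over $U-S$. Cover $S$ by finitely many relatively compact charts, with metrics $h_1,\dots,h_k$ as above, and let $h_0$ be the flat metric over $U-S$. Take a subordinate partition of unity $\chi_0,\dots,\chi_k$ whose members are locally smooth functions of finitely many holomorphic functions on $U$. Their pullbacks are smooth, and their differentials and complex Hessians vanish on vertical vectors. So the curvature form $\Theta$ of $\prod h_j^{\chi_j}$ is positive on non-zero vertical vectors. It has compact support.

In a small chart write $\om=i\partial\bar\partial\phi$ with $\phi$ invariant, and let $F$ be a tuple of generators of the invariant polynomials. On a relatively compact subset, $\phi-c|F|^2$ is plurisubharmonic for some $c>0$. The form $i\partial\bar\partial|F\circ\pi|^2$ is smooth and semipositive, and its kernel consists of the vertical vectors. By compactness, $c\,i\partial\bar\partial|F\circ\pi|^2+t\Theta$ is positive over that subset for small $t>0$. Finitely many such subsets cover the support of $\Theta$. Hence, for small $t$, the current $\pi^*\om+t\Theta$ has continuous strictly plurisubharmonic local potentials, which are smooth outside $\pi^{-1}(S)$.

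We finish with Richberg's regularization \cite{Ric}, in the form given by Varouchas \cite{Var}. If $\phi$ is continuous and strictly plurisubharmonic on an open set $B\subset\CC^3$ and $B_1\Subset B_2\Subset B$, then $\phi$ can be modified inside $B_2$ to a function of the same kind which is smooth on $B_1$ and wherever $\phi$ was smooth. Applying this successively on finitely many coordinate balls that cover $\pi^{-1}(S)$ we obtain $\wt\om$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:resol}]
Modify $\psi$ as in Proposition \ref{prop:model}, and let $\wt X$ be the union of $X-S$ and $\wt U$ along $U-S$. The pair $(\wt\om,\re\wt\Omega)$ is a Type IIA structure on $\wt U$. It agrees with $(\om,\psi)$ outside a compact subset, so it extends to $\wt X$.
\end{proof}

\section{Normalization of the $3$-form}\label{sec:norm}

Let $(N,\om,\psi)$ be a compact Type IIA manifold. Our aim is to solve $u(\psi+D\alpha)=h$ for a given function $h<u(\psi)$. We do so when $u(\psi)-h$ is smaller than a universal constant, and then iterate.

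Norms, covariant derivatives and the Laplacian $\Delta=\operatorname{div}\operatorname{grad}$ refer to the metric of $\psi$. We extend $u$ to non-primitive forms by composing with the projection onto the primitive part. The construction involves a large parameter $K$. Constants denoted by $c_j$ are universal, while $C$ may depend on all the data except $K$. We fix $p=96$ and use on $W^{1,p}$ the norm
$$
\|s\|_K=\|s\|_{L^p}+K^{-8}\|\nabla s\|_{L^p}.
$$
The Gagliardo--Nirenberg inequality gives
\begin{equation}\label{eq:sob}
\sup|s|\leq C\|s\|_{L^p}^{1-6/p}\|s\|_{W^{1,p}}^{6/p}\leq CK^{1/2}\|s\|_K.
\end{equation}

\subsection{The linearized equation}

\begin{lemma}\label{lem:linear}
There is a universal constant $c_2\geq1$ with the following property. There are a bounded operator $G\colon W^{1,p}(N)\to W^{3,p}(N)$ and a bounded operator $\Pi$ on $L^p(N)$, whose image is a finite-dimensional space of smooth functions, such that $Qs=D((Gs)\wh\psi)$ satisfies, for all large $K$,
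$$
\bigl\||\psi|^{-1}Qs\bigr\|_K\leq c_2\|s\|_K,\qquad \|du_\psi(Qs)+\Pi s-s\|_K\leq\tfrac14\|s\|_K.
$$
\end{lemma}

\begin{proof}
Cover $N$ by small geodesic balls, with universally bounded multiplicity, on which the metric is as close to the Euclidean one as we wish. The Calder\'on--Zygmund inequality \cite[Chapter 9]{GT}, a partition of unity and interpolation give
\begin{align*}
\|\nabla^2f\|_{L^p}&\leq c_1\|\Delta f\|_{L^p}+C\|f\|_{L^p},\\
\|\nabla^3f\|_{L^p}&\leq c_1\|\nabla\Delta f\|_{L^p}+C\|f\|_{W^{2,p}}.
\end{align*}
The constant $c_1$ is universal, because the derivatives of the metric and of the partition of unity only enter the lower order terms.

Let $G=(\Delta-\mu)^{-1}$ with $\mu>0$, and let $f=Gs$. Integrating $\Delta f-\mu f=s$ against $|f|^{p-2}f$ we get $\mu\|f\|_{L^p}\leq\|s\|_{L^p}$, and so $\|\Delta f\|_{L^p}\leq2\|s\|_{L^p}$. Thus $\|\nabla^2f\|_{L^p}\leq(2c_1+1)\|s\|_{L^p}$ for large $\mu$. By interpolation the norm of $G\colon L^p\to W^{1,p}$ tends to $0$ as $\mu\to\infty$.

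The symbol of the operator $f\mapsto|\psi|^{-1}D(f\wh\psi)$ is universally bounded by Lemma \ref{lem:alg}. So we can fix $\mu$ such that $q=|\psi|^{-1}Qs$ satisfies
$$
\|q\|_{L^p}\leq c_1'\|s\|_{L^p},\qquad \|\nabla q\|_{L^p}\leq c_1'\|\nabla s\|_{L^p}+C\|s\|_{L^p}
$$
with $c_1'$ universal. The first inequality of the lemma follows with $c_2=c_1'+1$.

By Lemma \ref{lem:alg} again, $f\mapsto du_\psi(D(f\wh\psi))$ differs from $\Delta$ by an operator of order at most one. Therefore $Rs=du_\psi(Qs)-s$ is bounded from $L^p$ to $W^{1,p}$, and hence compact on $L^p$. Choose $\Pi$ of finite rank, with smooth image, such that $R+\Pi$ has norm at most $\frac18$ on $L^p$. Then $\|(R+\Pi)s\|_K\leq(\frac18+CK^{-8})\|s\|_{L^p}$.
\end{proof}

We now fix a universal $\delta>0$ such that
\begin{equation}\label{eq:delta}
61\sqrt\delta<\e_0,\qquad 61\sqrt\delta\,c_0c_2\leq\tfrac18.
\end{equation}

\subsection{Approximate solutions}

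\begin{lemma}\label{lem:osc}
Let $\mathcal B$ be a compact subset of a finite-dimensional space of smooth functions, with $0<w<\delta$ for all $w\in\mathcal B$. For all large $K$ there are positive forms $\psi_w\in\psi+D\Omega^3(N)$, depending continuously on $w\in\mathcal B$ in the $C^\infty$ topology, such that:
\begin{enumerate}
\item $|\psi_w-\psi|\leq60\sqrt\delta\,|\psi|$ and $|\nabla\psi_w|\leq CK^7$.
\item $u(\psi_w)=u(\psi)-w+e_w$, where $\|e_w\|_K\leq C/K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a fine triangulation of $N$. For $1\leq j\leq7$ let $N_j$ be the union of the open stars, in the barycentric subdivision, of the barycentres of the $(j-1)$-simplices. These seven sets cover $N$, and their components are contractible and lie in coordinate charts. Choose functions $\phi_j$ on $N_j$ without critical points, and functions $\chi_j$ with compact support in $N_j$ such that $\sum\chi_j^2=1$.

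Consider the pairs $(x,\psi')$, where $x\in N_j$ and $\psi'$ is a primitive form at $x$ with $|\psi'-\psi|<\e_0|\psi|$. They form a manifold with contractible components. On it, the bundle $\Lambda^-_{d\phi_j}$ determined by $\psi'$ has smooth orthogonal sections $b_1,b_2$ of norm $\sqrt2$. Write $A_j(x,\psi')=\tau(b_1)$ and $B_j(x,\psi')=\tau(b_2)$.

The function $\ell(t)=(1-e^{-2t})/t$ is smooth and positive. Hence $a_j=\chi_j\sqrt{w\,\ell(\chi_j^2w)}$ is smooth, and it satisfies
$$
\tfrac12\log(1-a_j^2)=-\chi_j^2w,\qquad |a_j|\leq\sqrt{2\delta}.
$$
Put $\psi_0=\psi$ and define inductively
$$
\psi_j=\psi_{j-1}-K^{-2j}D\Bigl(a_j\cos(K^j\phi_j)A_j(\cdot,\psi_{j-1})+a_j\sin(K^j\phi_j)B_j(\cdot,\psi_{j-1})\Bigr).
$$
We claim that, for all $k\geq0$,
\begin{equation}\label{eq:ind}
|\psi_j-\psi|\leq8j\sqrt\delta\,|\psi|+C/K,\qquad |\nabla^k\psi_j|\leq C_kK^{jk}.
\end{equation}
By (\ref{eq:delta}), the first inequality ensures for large $K$ that $\psi_j$ is positive and that the next step is defined.

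Assume (\ref{eq:ind}) for $j-1$. We have $\psi_j=\psi_{j-1}+\eta_j+E_j$, where
$$
\eta_j=\sigma_{d\phi_j}\tau\bigl(a_j\cos(K^j\phi_j)b_1+a_j\sin(K^j\phi_j)b_2\bigr)
$$
is the term in which both derivatives produce a factor $K^j$. In the remaining terms at least one derivative falls on a factor whose $k$-th derivatives are $O(K^{(j-1)k})$. Therefore $|\nabla^kE_j|\leq C_kK^{jk-1}$. Lemma \ref{lem:alg} and the comparison between the norms of $\psi_{j-1}$ and $\psi$ give $|\eta_j|\leq8\sqrt\delta\,|\psi|$. This proves (\ref{eq:ind}).

Lemma \ref{lem:alg} also gives $u(\psi_{j-1}+\eta_j)=u(\psi_{j-1})-\chi_j^2w$. The function $e_j=u(\psi_j)-u(\psi_j-E_j)$ satisfies $|e_j|\leq C/K$ and $|\nabla e_j|\leq CK^{j-1}$. So $\psi_w=\psi_7$ and $e_w=\sum e_j$ have the required properties. All the constants are uniform on $\mathcal B$.
\end{proof}

\subsection{Exact solutions}

\begin{proposition}\label{prop:step}
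If $h$ is smooth and $0<u(\psi)-h<\delta$, there is a smooth positive form $\psi'\in\psi+D\Omega^3(N)$ with $u(\psi')=h$.
\end{proposition}

\begin{proof}
Let $G$, $Q$ and $\Pi$ be as in Lemma \ref{lem:linear}. Choose a closed ball $B$ around $0$ in the image of $\Pi$, so small that $w(t)=u(\psi)-h+t$ takes values in $(0,\delta)$ for all $t\in B$. Lemma \ref{lem:osc} provides forms $\psi^t=\psi_{w(t)}$ with
$$
u(\psi^t)=h-t+e^t,\qquad \|e^t\|_K\leq C_*/K.
$$
On the ball $\|s\|_K\leq2C_*/K$ of $W^{1,p}(N)$ consider the map
$$
\mathcal F_t(s)=u(\psi^t+Qs)-u(\psi^t)+\Pi s.
$$
On this ball $\sup|Qs|\leq CK^{-1/2}$ by (\ref{eq:sob}). For large $K$ we thus have
\begin{equation}\label{eq:close}
|\psi^t+Qs-\psi|\leq61\sqrt\delta\,|\psi|.
\end{equation}
So $\psi^t+Qs$ is positive, and $\mathcal F_t$ is a $C^1$ map into $W^{1,p}(N)$. Its differential at $s$ is
$$
\dot s\longmapsto du_\psi(Q\dot s)+\Pi\dot s+m(q),
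$$
where $m=|\psi|(du_{\psi^t+Qs}-du_\psi)$ and $q=|\psi|^{-1}Q\dot s$. From (\ref{eq:lip}), (\ref{eq:delta}) and (\ref{eq:close}) we get $c_2\sup|m|\leq\frac18$. In addition, $|\nabla m|\leq C(K^7+|\nabla Qs|)$. Using (\ref{eq:sob}) we obtain
\begin{align*}
\|m(q)\|_K&\leq\sup|m|\,\|q\|_K+CK^{-1}\|q\|_{L^p}+C\|Qs\|_K\sup|q|\\
&\leq\bigl(\tfrac18+CK^{-1/2}\bigr)\|\dot s\|_K.
\end{align*}
By Lemma \ref{lem:linear}, for large $K$ the differential of $\mathcal F_t$ differs from the identity by an operator of norm at most $\frac12$. Since $\mathcal F_t(0)=0$, the map $s\mapsto s-\mathcal F_t(s)-e^t$ is a contraction of the ball into itself. Its fixed point $s_t$ depends continuously on $t$ and satisfies
$$
u(\psi^t+Qs_t)=h-t-\Pi s_t.
$$

Neither $\Pi$ nor $B$ depends on $K$, while $\|s_t\|_{L^p}\leq2C_*/K$. So for large $K$ the map $t\mapsto-\Pi s_t$ sends $B$ into itself, and it has a fixed point $t$ by Brouwer's theorem. For this $t$ the function $f=Gs_t$ solves
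$$
u\bigl(\psi^t+D(f\wh\psi)\bigr)=h.
$$
This is a scalar equation of second order with smooth coefficients. By Lemma \ref{lem:alg} and the bound on $m$, the symbol of its linearization at $f$ is at least $\frac78|\xi|^2$. Since $f\in W^{3,p}\subset C^{2,1/2}$, elliptic regularity \cite[Lemma 17.16]{GT} shows that $f$ is smooth. We take $\psi'=\psi^t+D(f\wh\psi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:norm}]
Let $h=\log(v^2/4)$, so that $h<u(\psi)$. Choose $n$ with $u(\psi)-h<n\delta$. As $\delta$ is universal, we can apply Proposition \ref{prop:step} successively to the functions $u(\psi)-\frac kn(u(\psi)-h)$, for $k=1,\dots,n$. The last step gives $\psi'$. If $v$ is a constant smaller than $\min|\psi|$, then $(\om,2\psi'/v)$ is symplectic half-flat.
\end{proof}

\section{Topology of the resolution}\label{sec:topo}

Let $\pi\colon\wt X\to X$ be the resolution constructed in section \ref{sec:resol}.

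\begin{proposition}\label{prop:pi1}
The map $\pi$ induces an isomorphism $\pi_1(\wt X)\cong\pi_1(X)$.
\end{proposition}

\begin{proof}
A resolution of a complex space with quotient singularities induces an isomorphism of fundamental groups \cite[Theorem 7.8]{Kol}. This applies to each component of $U$. The claim follows by comparing the Seifert--van Kampen decompositions $X=U\cup(X-S)$ and $\wt X=\wt U\cup(X-S)$, which have the same overlap.
\end{proof}

Suppose now that every isotropy group has exponent at most $2$. Then the singularities are $\CC\times(\CC^2/\{\pm1\})$ and $\CC^3/\ZZ_2^2$, where $\ZZ_2^2$ acts by even changes of sign. In the second case $S$ has three branches, which are the images of the coordinate axes. Let $n\colon\Sigma\to S$ be the normalization, which separates these branches. It is a compact Riemann surface.

\begin{proposition}\label{prop:betti}
If moreover $b_3(X)=0$ and every component of $\Sigma$ is a sphere, then $b_3(\wt X)=0$ and $b_2(\wt X)=b_2(X)+b_0(\Sigma)$.
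\end{proposition}

\begin{proof}
Over a point with isotropy $\ZZ_2$ the fibre of $\pi$ is a rational curve, on which the exceptional divisor has degree $-2$.

The resolution of $\CC^3/\ZZ_2^2$ by clusters is toric, crepant and invariant under permutations of the coordinates. So it is given by the subdivision of a triangle into four by the midpoints of its sides. There are three exceptional divisors $E_1,E_2,E_3$, one over each branch. The central fibre consists of the three rational curves $E_i\cap E_j$, which meet at one point. The degree of $E_k$ on $E_i\cap E_j$ is $-1$ if $k\in\{i,j\}$ and $1$ otherwise, and this matrix is invertible over $\QQ$.

It follows that $R^q\pi_*\QQ=0$ for $q\neq0,2$ and that $\pi_*\QQ=\QQ$. Sending each local branch of $S$ to the class of the divisor over it defines an isomorphism $n_*\QQ\cong R^2\pi_*\QQ$. The Leray spectral sequence yields the exact sequence
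$$
0\to H^2(X)\to H^2(\wt X)\to H^0(\Sigma)\to H^3(X)\to H^3(\wt X)\to H^1(\Sigma),
$$
which proves the statement.
\end{proof}

\section{Symplectic half-flat manifolds with $b_3=0$}\label{sec:ex}

\subsection{Twistor orbifolds}
Let $Z=\SO_0(4,1)/\mathrm U(2)$ be the twistor space of the hyperbolic space $\HH^4$, that is, the bundle of unit self-dual $2$-forms. It carries an $\SO_0(4,1)$-invariant symplectic half-flat structure \cite{PR,Xu}. Thus every cocompact lattice $\Lambda\subset\SO_0(4,1)$ defines a compact Type IIA orbifold $X_\Lambda=\Lambda\backslash Z$. By Theorems \ref{thm:resol} and \ref{thm:norm}, its resolution $\wt X_\Lambda$ is a compact symplectic half-flat manifold. We write $Y_\Lambda=\Lambda\backslash\HH^4$.

\begin{lemma}\label{lem:twistor}
We have $\pi_1(\wt X_\Lambda)\cong\pi_1(Y_\Lambda)$ and $b_k(X_\Lambda)=b_k(Y_\Lambda)+b_{k-2}(Y_\Lambda)$.
\end{lemma}

\begin{proof}
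Both $Z$ and $\HH^4$ are simply connected. By Armstrong's theorem \cite{Arm}, the fundamental group of either quotient is $\Lambda$ modulo the subgroup generated by the elements with a fixed point. These elements are the same for both actions, because every rotation of $S^2$ has a fixed point. The first claim now follows from Proposition \ref{prop:pi1}.

Let $\Lambda'\subset\Lambda$ be a torsion-free normal subgroup of finite index. The Leray--Hirsch theorem applies to the sphere bundle $X_{\Lambda'}\to Y_{\Lambda'}$, using the Euler class of the vertical tangent bundle. This class is invariant under $\Lambda/\Lambda'$, and taking invariants gives the second claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (2)]
Panov and Petrunin \cite{PP} proved that every finitely presented group is isomorphic to $\pi_1(Y_\Lambda)$ for some cocompact lattice $\Lambda\subset\SO_0(4,1)$; see also \cite{FP2}. The result follows from Lemma \ref{lem:twistor}.
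\end{proof}

\subsection{The simply connected examples}
Let $P\subset\HH^4$ be a compact convex right-angled polytope, with $f_0$ vertices and $f_2$ two-dimensional faces. Let $W$ be the group generated by the reflections in its facets, and let $\Lambda\subset W$ be the subgroup that preserves the orientation. When $P$ is the right-angled $120$-cell, $X_\Lambda$ is the orbifold used in \cite{FP1}.

\begin{proposition}\label{prop:ex}
The manifold $\wt X_\Lambda$ is simply connected, with $b_3=0$ and $b_2=1+f_0+f_2$.
\end{proposition}

\begin{proof}
The space $Y_\Lambda$ is the double of $P$, which is homeomorphic to $S^4$. By Lemma \ref{lem:twistor}, $\wt X_\Lambda$ is simply connected, $b_2(X_\Lambda)=1$ and $b_3(X_\Lambda)=0$.

The stabilizer in $W$ of a point of $P$ is generated by the reflections in the facets through it, and these commute. So the isotropy groups of $X_\Lambda$ have exponent at most $2$. The branches of $S$ through a point correspond to the non-trivial elements of its isotropy group. Hence $\Sigma$ is the disjoint union, over the conjugacy classes of involutions $\gamma\in\Lambda$, of the quotients of the fixed set $Z^\gamma$ by the centralizer of $\gamma$.

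Every involution of $\Lambda$ is conjugate in $W$ to the product of the four reflections at a vertex, or to the product of the two reflections at a two-dimensional face. Different faces give different elements in the abelianization of $W$. Each of these products commutes with a reflection, so its conjugacy classes in $W$ and in $\Lambda$ coincide. Thus there are $f_0+f_2$ classes.

For a vertex, $\gamma$ acts as $-\mathrm{Id}$ on the tangent space of $\HH^4$, and $Z^\gamma$ is the twistor fibre. The centralizer acts on it by a finite group of rotations, and the quotient is a sphere.

For a two-dimensional face $F$, the involution $\gamma$ is the rotation by $\pi$ about the plane $H$ that contains $F$. At each point of $H$ it fixes exactly two unit self-dual forms, one for each orientation of $H$. So $Z^\gamma$ is the orientation cover of $H$. The centralizer of $\gamma$ is the stabilizer of $H$ in $\Lambda$. It contains the products $r_1r$, where $r_1$ is the reflection in a facet containing $F$ and $r$ is the reflection in a facet that meets $F$ in an edge. Since $P$ is a strict fundamental domain for $W$, the centralizer acts on $H$ as the reflection group of the polygon $F$. The quotient of $Z^\gamma$ is therefore the double of $F$, which is again a sphere.

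The statement now follows from Proposition \ref{prop:betti}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (1)]
The right-angled $120$-cell has $f_0=600$ and $f_2=720$, and gives an example with $b_2=1321$. The union of a right-angled polytope with its reflection in a facet is a convex right-angled polytope of twice the volume. Since hyperbolic simplices have bounded volume, $f_0$ tends to infinity when this operation is iterated. Proposition \ref{prop:ex} then provides the required manifolds.

Finally, a compact simply connected K\"ahler threefold with $c_1=0$ has trivial canonical bundle, and hence $b_3\geq2$. So these manifolds admit no such structure.
\end{proof}

\begin{remark}
The first Chern class is invariant under deformations of a symplectic form. Hence the symplectic forms of the simply connected examples cannot be deformed to K\"ahler forms. Their calibration $\psi$ is exact, so it calibrates no closed submanifold.
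\end{remark}

\begin{thebibliography}{99}

\bibitem{Arm} M. A. Armstrong, \emph{The fundamental group of the orbit space of a discontinuous group}, Proc. Cambridge Philos. Soc. 64 (1968), 299--301.

\bibitem{dBT} P. de Bartolomeis and A. Tomassini, \emph{On solvable generalized Calabi--Yau manifolds}, Ann. Inst. Fourier 56 (2006), 1281--1296.

\bibitem{BKR} T. Bridgeland, A. King and M. Reid, \emph{The McKay correspondence as an equivalence of derived categories}, J. Amer. Math. Soc. 14 (2001), 535--554.

\bibitem{CT} D. Conti and A. Tomassini, \emph{Special symplectic six-manifolds}, Q. J. Math. 58 (2007), 297--311.

\bibitem{FPPZ} T. Fei, D. H. Phong, S. Picard and X. Zhang, \emph{Geometric flows for the Type IIA string}, Camb. J. Math. 9 (2021), 693--807.

\bibitem{FMOU} M. Fern\'andez, V. Manero, A. Otal and L. Ugarte, \emph{Symplectic half-flat solvmanifolds}, Ann. Global Anal. Geom. 43 (2013), 367--383.

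\bibitem{FP1} J. Fine and D. Panov, \emph{Hyperbolic geometry and non-K\"ahler manifolds with trivial canonical bundle}, Geom. Topol. 14 (2010), 1723--1763.

\bibitem{FP2} J. Fine and D. Panov, \emph{The diversity of symplectic Calabi--Yau six-manifolds}, J. Topol. 6 (2013), 644--658.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem{Hit} N. Hitchin, \emph{The geometry of three-forms in six dimensions}, J. Differential Geom. 55 (2000), 547--576.

\bibitem{JK} D. Joyce and S. Karigiannis, \emph{A new construction of compact torsion-free $\Gtwo$-manifolds by gluing families of Eguchi--Hanson spaces}, J. Differential Geom. 117 (2021), 255--343.

\bibitem{Kol} J. Koll\'ar, \emph{Shafarevich maps and plurigenera of algebraic varieties}, Invent. Math. 113 (1993), 177--215.

\bibitem{MM} L. Mart\'in-Merch\'an, \emph{A compact non-formal closed $\Gtwo$ manifold with $b_1=1$}, arXiv:2005.04924.

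\bibitem{May} L. H. Mayther, \emph{Relative $h$-principles for closed stable forms}, arXiv:2309.08721.

\bibitem{Nash} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. 60 (1954), 383--396.

\bibitem{PP} D. Panov and A. Petrunin, \emph{Telescopic actions}, Geom. Funct. Anal. 22 (2012), 1814--1831.

\bibitem{PR} F. Podest\`a and A. Raffero, \emph{Homogeneous symplectic half-flat $6$-manifolds}, Ann. Global Anal. Geom. 55 (2019), 1--15.

\bibitem{Rez} A. G. Reznikov, \emph{Symplectic twistor spaces}, Ann. Global Anal. Geom. 11 (1993), 109--118.

\bibitem{Ric} R. Richberg, \emph{Stetige streng pseudokonvexe Funktionen}, Math. Ann. 175 (1968), 257--286.

\bibitem{TY1} L.-S. Tseng and S.-T. Yau, \emph{Cohomology and Hodge theory on symplectic manifolds: II}, J. Differential Geom. 91 (2012), 417--443.

\bibitem{TY2} L.-S. Tseng and S.-T. Yau, \emph{Generalized cohomologies and supersymmetry}, Comm. Math. Phys. 326 (2014), 875--885.

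\bibitem{Var} J. Varouchas, \emph{Stabilit\'e de la classe des vari\'et\'es k\"ahl\'eriennes par certains morphismes propres}, Invent. Math. 77 (1984), 117--127.

\bibitem{Xu} F. Xu, \emph{$\SU(3)$-structures and special Lagrangian geometries}, arXiv:math/0610532.

\end{thebibliography}

\end{document}
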